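\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Vf}{V^\flat}
\newcommand{\wn}[1]{\|#1\|_*}

\title{Complete Asymptotics for the Density of States of Incommensurate Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The local density of states of a Schr\"odinger operator with a smooth periodic potential has a complete asymptotic expansion at high energy. Parnovski and Shterenberg conjectured that periodicity is not needed. For incommensurate potentials in dimension $d\ge2$, the known results require arithmetic conditions, one of which fails for square and hexagonal bilayers at every incommensurate twist angle. We prove the conjecture for all smooth quasi-periodic potentials in the plane, with a remainder that is uniform in the frequencies, and for all trigonometric polynomials in any dimension. The proof shows that waves remain on islands in momentum space for longer than any power of the energy.
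\end{abstract}
\maketitle

\section{Introduction}

At high energy, the local density of states of $H=-\Delta+V$ on $L^2(\R^d)$ is formally a series in decreasing powers of the energy, with coefficients that depend locally on $V$. After smoothing in energy, this expansion is valid whenever $V$ and all its derivatives are bounded. Parnovski and Shterenberg \cite{PS16} conjectured that it also holds without smoothing. This is known for compactly supported potentials \cite{PopovShubin,Vainberg}, for periodic potentials \cite{ShenkShubin,PS09,PS12,PS16}, and in one dimension \cite{GPS}.

For incommensurate potentials in dimension $d\ge 2$, the strongest results known to us are those of Parnovski and Shterenberg \cite{PS12,PS16} and Ivrii \cite{Ivrii}. They impose Diophantine conditions on the frequencies of $V$. They also impose a discreteness condition, called Condition A: any $d$ vectors of the frequency module must generate a discrete group. Condition A is required even when $V$ is a trigonometric polynomial. It holds for generic frequencies, but it fails for two square or two hexagonal layers at every incommensurate twist angle (Section \ref{sec:examples}). The multiscale methods of \cite{KS,KPS} give absolutely continuous spectrum at high energy under other arithmetic conditions, but do not address this expansion. We also recall lecture announcements by Parnovski of counterexamples to the conjecture in its full generality, and of further positive cases. We have not seen that work in written form and cannot compare with it.

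In this paper we prove the conjecture for every smooth quasi-periodic potential in the plane, with no condition on the frequencies. In particular, the spectral function of a twisted bilayer satisfies
\begin{equation}\label{e:planar}
 e(\lambda;x,x)=\frac{\lambda-V(x)}{4\pi}+O(\lambda^{-N})\qquad\text{for every }N,
\end{equation}
uniformly in the position, the interlayer shift and the twist angle. In every dimension we remove Condition A. This proves the conjecture for all trigonometric polynomials, and for all smooth quasi-periodic potentials with algebraic frequencies. We do not settle the case in which $d\ge3$, there are infinitely many Fourier modes, and the frequencies are of Liouville type.

Our approach resembles an idea of Massatt, Carr, Luskin and Ortner \cite{MCLO}. They showed that if the strongly coupled momenta of a bilayer do not wind around the Brillouin zone, then these momenta split into islands, and truncation to an island converges at a rate independent of the smoothing width. We show that the resonant momenta on a large Fermi sphere split in the same way, and use this to remove the smoothing altogether. The step of combining a gauge transform with long-time propagation and a Tauberian argument is due to Ivrii \cite{Ivrii}. The main new ingredient is an almost conserved operator in the plane whose construction needs no lower bound on the lengths of the frequencies or on the angles between them.

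{\it Outline:} Section \ref{sec:setting} recalls the smoothed expansion and states our assumptions. Section \ref{sec:main} constructs the islands and states the main results. Section \ref{sec:examples} applies them to twisted bilayers and quasicrystals, and Section \ref{sec:conclusions} draws conclusions. The proofs are collected in Section \ref{sec:proofs}.

\section{Incommensurate Potentials}\label{sec:setting}

\subsection{The Smoothed Density of States}
Let $d\ge2$, $D=-i\nabla$ and $H_0=-\Delta$. Let $H=H_0+V$, where $V$ is real and belongs to the space $C_b^\infty(\R^d)$ of functions that are bounded together with all derivatives. The {\em spectral function} $e(\lambda;x,y)$ is the kernel of $\one_{(-\infty,\lambda]}(H)$. For $V=0$ it equals $e_0(\lambda;x-y)$, where
\[
 e_0(\lambda;z)=(2\pi)^{-d}\int_{|\xi|^2\le\lambda}e^{i\xi\cdot z}\,d\xi,\qquad e_0(\lambda;0)=c_d\lambda^{d/2}.
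\]
Since $e_0(\lambda;z)=\lambda^{d/2}F(\sqrt\lambda\,z)$ with $F\in C_b^\infty$, we have
\begin{equation}\label{e:free}
 |\partial_\lambda^ke_0(\lambda;z)|\le C_{k,T}\,\lambda^{(d-k)/2}\qquad\text{for }|z|\le T,\ \lambda\ge1 .
\end{equation}
The {\em heat coefficients} are defined by $a_0=1$ and
\[
 a_k(x,y)=-\int_0^1s^{k-1}(Ha_{k-1})(y+s(x-y),y)\,ds,
\]
where $H$ acts in the first variable. The functions $a_k(\cdot,y)$ are bounded in $C_b^\infty$ uniformly in $y$, and
\begin{equation}\label{e:transport}
 \bigl(k+(x-y)\cdot\nabla_x\bigr)a_k=-Ha_{k-1},\qquad a_1(x,x)=-V(x).
\end{equation}

Throughout, $\rho=\sqrt\lambda$ is large. Constants $C,c>0$ do not depend on $\rho$, on time, or on points and directions in $\R^d$. A quantity is {\em negligible} if it is $O(\rho^{-N})$ for every $N$, with the same uniformity. The next lemma is a form of the Hadamard parametrix \cite[Section 17.4]{Hormander}.

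\begin{lemma}\label{lem:smooth}
Let $K\ge2d$, and let $f\in C_c^\infty((-2\rho^2,2\rho^2))$ satisfy $|f^{(j)}|\le C_j\rho^{-j/2}$ for all $j\geq 0$. Then
\[
 \Bigl\|f(H)\delta_y-\sum_{k=0}^K(-1)^ka_k(\cdot,y)\,f^{(k)}(H_0)\delta_y\Bigr\|_{H^{2d}(\R^d)}\le C\rho^{3d+1-K/2}.
\]
\end{lemma}
\begin{proof}See Section \ref{pf:smooth}.\end{proof}

\subsection{Assumptions on the Potential}
Our standing assumption is that $V$ is well approximated by short exponential sums.

\begin{assumption}\label{as:sparse}
For every $\delta\in(0,1)$ and all $\rho\ge\rho_0(\delta)$, there is a real trigonometric polynomial $\Vf=\sum_{\theta\in\Theta}V_\theta e^{i\theta\cdot x}$, with $0\in\Theta=-\Theta$, such that
\[
 \#\Theta\le\rho^\delta,\qquad \max_{\theta\in\Theta}|\theta|\le\rho^\delta,\qquad\|V-\Vf\|_\infty\le\rho^{-1/\delta}.
\]
\end{assumption}

Each $V_\theta$ is the mean of $\Vf e^{-i\theta\cdot x}$, so $\sum|V_\theta|\le C\rho^\delta$. We write $\Theta_k$ for the set of sums of $k$ elements of $\Theta$. The second assumption is needed only when $d\ge3$.

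\begin{assumption}\label{as:angles}
For every $\delta\in(0,1)$, every $k$ and all large $\rho$, the polynomial in Assumption \ref{as:sparse} can be chosen so that $|\theta_1\wedge\dots\wedge\theta_j|\ge\rho^{-\delta}$ whenever $\theta_1,\dots,\theta_j\in\Theta_k$ are linearly independent.
\end{assumption}

These assumptions play the role of Conditions B and C of \cite{PS12}. Every smooth quasi-periodic potential satisfies the first, and every trigonometric polynomial satisfies both (Proposition \ref{prop:examples}).

\subsection{Momentum Space Formulation}
We work with finite sums
\begin{equation}\label{e:class}
 A=\sum_\theta e^{i\theta\cdot x}\,b_\theta(D),\qquad \wn{A}:=\sum_\theta\|b_\theta\|_\infty,
\end{equation}
where the symbols $b_\theta$ are bounded and measurable. The vectors $\theta$ are the {\em frequencies} of $A$. The operator $A$ moves momentum $\xi$ to $\xi+\theta$ with amplitude $b_\theta(\xi)$. The norm $\wn{\cdot}$ is submultiplicative and dominates the operator norm, and
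\begin{equation}\label{e:comm}
 [H_0,A]=\sum_\theta e^{i\theta\cdot x}\bigl(|D+\theta|^2-|D|^2\bigr)b_\theta(D).
\end{equation}

Conservation of energy keeps the momentum near the Fermi sphere for all time. To state this, let $P_I=\one_I(H/\rho^2)$ and $Q_I=\one_I(H_0/\rho^2)$.

\begin{lemma}\label{lem:shell}
Let Assumption \ref{as:sparse} hold, and let $I,I'\subset(0,\infty)$ be compact intervals with $I$ in the interior of $I'$. Then $\|(1-Q_{I'})P_I\|$ and $\|(1-P_{I'})Q_I\|$ are negligible. Consequently, $\sup_{t\in\R}\|(1-Q_{I'})e^{-itH}Q_I\|$ is negligible.
\end{lemma}
\begin{proof}See Section \ref{pf:shell}.\end{proof}

\section{Removing the Smoothing}\label{sec:main}

\subsection{Motivation}
Lemma \ref{lem:smooth} resolves the energy only to width $\rho^{1/2}$. To reach width $\rho^{-N}$, we must show that a wave emitted at $y$ does not return during times up to $\rho^N$. Locality in real space is of no use here, since the wave travels a distance of order $\rho^{N+1}$.

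As in \cite{MCLO}, we ask instead which momenta the wave can reach. The Fermi sphere is connected, but the only effective hops are those that nearly conserve kinetic energy. We will show that such hops cannot carry the wave around the sphere. The wave therefore stays on an island of momenta that all point into one half-space, and it moves away at speed at least $\rho$.

In \cite{PS12,PS16}, Condition A makes the islands finite sets, so that their eigenvalues can be analyzed. Our argument needs only the diameter of an island, and never uses its spectrum.

\subsection{Construction of the Islands}
\begin{definition}
A hop from $\xi$ to $\xi+\theta$ is {\em resonant} if $\bigl||\xi+\theta|^2-|\xi|^2\bigr|\le\rho^{1/2}$. An operator \eqref{e:class} is {\em resonant} if $b_\theta(\xi)=0$ for every hop that is not resonant. A {\em chain} is a finite sequence of momenta joined by resonant hops.
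\end{definition}

The first lemma follows the geometry of resonances in \cite{Nekhoroshev,PS12}. It requires no discreteness.

\begin{lemma}\label{lem:chain}
Let $R\ge1\ge\kappa>0$. Suppose that the hops $\theta$ of a chain have length at most $R$, and that $|\theta_1\wedge\dots\wedge\theta_j|\ge\kappa$ for any linearly independent hops $\theta_1,\dots,\theta_j$. Then the diameter of the chain is at most $(3dR^d/\kappa)^d(\rho^{1/2}+2R)$.
\end{lemma}
\begin{proof}See Section \ref{pf:chain}.\end{proof}

The other hops are removed by the gauge transform of \cite{Sobolev,PS12}. Sharp cut-offs suffice for our purposes.

\begin{lemma}\label{lem:gauge}
For each integer $M\ge10$ there is $k=k(M)$ with the following property. Let $\Theta$ be as in Assumption \ref{as:sparse} with $\delta\le1/M$, and let $\rho$ be large. Then there are a unitary $U$ and a self-adjoint resonant $W$ with frequencies in $\Theta_k$ such that
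\[
 \|UHU^*-H_0-W\|\le C\rho^{1-M/3}.
\]
Moreover, $U$ is within $C\rho^{1-M/3}$ of an operator \eqref{e:class} with frequencies in $\Theta_k$.
\end{lemma}
\begin{proof}See Section \ref{pf:gauge}.\end{proof}

Without Assumption \ref{as:angles} these lemmas are not enough. If $|\theta|$ is very small, then every hop by $\theta$ is resonant, and a chain can wind around the whole sphere. In the plane we get around this by measuring resonance through the {\em direction} of $\theta$ alone. The directions that are nearly orthogonal to some frequency do not wind around the Fermi circle, and the gaps between them act as barriers. This is a quantum counterpart of confinement by invariant tori in two degrees of freedom \cite{Arnold}.

\begin{lemma}\label{lem:barrier}
Let $d=2$ and let Assumption \ref{as:sparse} hold. For each integer $M\ge10$, each unit vector $\omega$ and all large $\rho$, there is an operator $G$ of the form \eqref{e:class} with the following properties.
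\begin{enumerate}
\item Its frequencies have length at most $C\rho^{1/20}$. Its symbols vanish for $|\xi|\ge4\rho$, and wherever the angle between $\xi$ and $\omega$ exceeds $1/10$.
\item $Gv=v$ if $\hat v$ is supported in $\{|\xi-\rho\omega|\le\rho/100\}$.
\item $\|G\|\le C$, $\|[H,G]\|\le C\rho^2$, and
\[
 \bigl\|[H,G]\,\one(\rho/2\le|D|\le2\rho)\bigr\|\le C\rho^{2-M/2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}See Section \ref{pf:barrier}.\end{proof}

Either construction confines the momentum.

\begin{thm}\label{thm:confine}
Let Assumption \ref{as:sparse} hold. If $d\ge3$, let Assumption \ref{as:angles} hold as well. Then for every $N$, every unit vector $\omega$ and all $|t|\le\rho^N$,
\[
 \bigl\|\one(|D-\rho\omega|>\rho/4)\;e^{-itH}\;\one(|D-\rho\omega|\le\rho/100)\bigr\|\le C_N\rho^{-N}.
\]
\end{thm}
\begin{proof}See Section \ref{pf:confine}.\end{proof}

\subsection{Complete Asymptotics}
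Fix a real $\psi\in C_c^\infty((0.999,1.001))$ that equals $1$ near $1$. The wave emitted at $y$ is
\[
 u_y:=\psi(H/\rho^2)\delta_y .
\]

\begin{lemma}\label{lem:return}
Under the assumptions of Theorem \ref{thm:confine}, we have $\|u_y\|\le C\rho^{d/2}$. For fixed $T$ and $N$, the quantity $\langle e^{-itH}u_y,u_x\rangle$ is negligible for $|x-y|\le T$ and $(T+3)/\rho\le|t|\le\rho^N$.
\end{lemma}
\begin{proof}See Section \ref{pf:return}.\end{proof}

We can now state the main result.

\begin{thm}\label{thm:main}
Let Assumption \ref{as:sparse} hold. If $d\ge3$, let Assumption \ref{as:angles} hold as well. Then for every $K$ and $T$ there are $C$ and $\lambda_0$ such that
\[
 \Bigl|e(\lambda;x,y)-\sum_{k=0}^{K-1}a_k(x,y)\,\partial_\lambda^ke_0(\lambda;x-y)\Bigr|\le C\lambda^{(d-K)/2}
\]
for all $\lambda\ge\lambda_0$ and $|x-y|\le T$. If $d=2$, then $C$ and $\lambda_0$ depend on $V$ only through the bounds on $V$ and its derivatives, and the function $\rho_0$.
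\end{thm}
\begin{proof}See Section \ref{pf:main}.\end{proof}

The {\em integrated density of states} $\mathcal N(\lambda)$ is the mean of $e(\lambda;x,x)$ over $x\in\R^d$ \cite{Shubin}.

\begin{corollary}\label{cor:dos}
Under the same assumptions, the following hold for every $K$ as $\lambda\to\infty$.
\begin{enumerate}
\item Uniformly in $x$,
\[
 e(\lambda;x,x)=c_d\sum_{k=0}^{K-1}a_k(x,x)\,\partial_\lambda^k\lambda^{d/2}+O(\lambda^{d/2-K}).
\]
The same holds for $\mathcal N(\lambda)$ with each $a_k(x,x)$ replaced by its mean. For $d=2$ the expansion reduces to \eqref{e:planar}.
\item A spectral gap at energy $\lambda$ has length $O(\lambda^{-K})$.
\item A normalized eigenfunction $u$ with eigenvalue $\lambda$ satisfies $\|u\|_\infty=O(\lambda^{-K})$.
\end{enumerate}
\end{corollary}
\begin{proof}See Section \ref{pf:main}.\end{proof}

\section{Examples}\label{sec:examples}

We first verify the assumptions for quasi-periodic potentials.

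\begin{prop}\label{prop:examples}
Let $V(x)=\mathcal V(\Omega x)$, where $\mathcal V\in C^\infty(\R^m/2\pi\Z^m)$ is real and $\Omega\in\R^{m\times d}$.
\begin{enumerate}
\item Assumption \ref{as:sparse} holds. The function $\rho_0$ can be chosen uniformly for $\mathcal V$ and $\Omega$ in bounded sets.
\item Assumption \ref{as:angles} holds if $\mathcal V$ is a trigonometric polynomial, or if the entries of $\Omega$ are algebraic. It also holds for almost every $\Omega$.
\end{enumerate}
\end{prop}
\begin{proof}See Section \ref{pf:examples}.\end{proof}

Let $R_\varphi$ be the rotation of the plane by $\varphi$, and consider the twisted bilayer
\[
 V(x)=V_1(R_{\varphi/2}x)+V_2(R_{-\varphi/2}x+b),
\]
where $V_1$ and $V_2$ are smooth and periodic. By Proposition \ref{prop:examples} and Theorem \ref{thm:main}, formula \eqref{e:planar} holds uniformly in $x$, $b$ and $\varphi$. Commensurate, Diophantine and Liouville angles all obey the same estimate. The same is true for any finite number of layers.

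These potentials are not covered by \cite{PS12,PS16,Ivrii}. Suppose that the frequencies of $V_1$ and of $V_2$ generate the same square or hexagonal lattice. This lattice contains nonzero vectors $p,p'$ with $R_{\pi/2}p'=\sigma p$, where $\sigma=1$ or $\sqrt3$ respectively. The frequency module of $V$ then contains the parallel vectors
\[
 (R_{\varphi/2}+R_{-\varphi/2})p=2\cos(\varphi/2)\,p,\qquad (R_{\varphi/2}-R_{-\varphi/2})p'=2\sigma\sin(\varphi/2)\,p .
\]
If they generate a discrete group, then $\sigma\tan(\varphi/2)$ is rational or infinite. In that case $e^{i\varphi}$ lies in $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$ respectively, and the layers are commensurate. So Condition A fails at every incommensurate angle.

In three dimensions, the frequency module of an icosahedral quasicrystal is invariant under multiplication by the golden ratio, so it also violates Condition A. Its generators have algebraic coordinates, so Theorem \ref{thm:main} applies.

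\section{Conclusions}\label{sec:conclusions}

The high-energy expansion of the density of states follows from one property of momentum space, namely that resonant hops do not carry a wave around the Fermi sphere. In the plane this holds for every smooth quasi-periodic potential, so the expansion does not depend on the arithmetic of the twist angle. In higher dimensions it holds for trigonometric polynomials and under a Diophantine condition, with no discreteness assumption.

Two questions remain open here. For $d\ge3$ the resonant directions form a connected web, so the barrier construction does not apply, and we do not know whether Assumption \ref{as:angles} can be dropped. Also, Corollary \ref{cor:dos} shows that high-energy gaps are shorter than any power of the energy at every twist angle, but it does not show that they are absent.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:smooth}}\label{pf:smooth}
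For $z\notin\R$, let $F_k=k!\,(H_0-z)^{-k-1}\delta_y$. Taking Fourier transforms gives, for $k\ge1$,
\[
 (H_0-z)F_k=kF_{k-1},\qquad -2\nabla F_k=(x-y)F_{k-1}.
\]
By \eqref{e:transport}, it follows that $(H-z)(a_kF_k)=(Ha_k)F_k-(Ha_{k-1})F_{k-1}$ for $k\ge1$. Also $(H-z)F_0=\delta_y+(Ha_0)F_0$. We sum over $k$ and invert $H-z$, which is a bijection $H^{s+2}\to H^s$ for every $s$. This gives
\begin{equation}\label{e:parametrix}
 (H-z)^{-1}\delta_y=\sum_{k=0}^Ka_kF_k-(H-z)^{-1}\bigl[(Ha_K)F_K\bigr].
\end{equation}

By rescaling the standard construction \cite[Chapter 8]{DS}, the function $f$ has an almost analytic extension $\tilde f$ supported in $\{|\mathrm{Re}\,z|\le2\rho^2,\ |\mathrm{Im}\,z|\le\rho^{1/2}\}$, with
\[
 |\bar\partial\tilde f(z)|\le C\rho^{-1/2}\bigl(|\mathrm{Im}\,z|/\rho^{1/2}\bigr)^{K+2}.
\]
We integrate \eqref{e:parametrix} against $\pi^{-1}\bar\partial\tilde f$. By the Helffer--Sj\"ostrand formula, the left side becomes $f(H)\delta_y$, and $F_k$ becomes $(-1)^kf^{(k)}(H_0)\delta_y$.

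It remains to bound the last term. Treating $|\xi|\le2\rho$ and $|\xi|>2\rho$ separately, we find $\|F_K\|_{H^{2d}}\le C\rho^{5d/2}|\mathrm{Im}\,z|^{-K-1}$ on the support of $\tilde f$. Multiplication by $Ha_K$ is bounded on $H^{2d}$. Since $H^{2d}$ is the domain of the $d$th power of $H$, the resolvent has norm at most $C/|\mathrm{Im}\,z|$ on this space. The support of $\tilde f$ has area at most $C\rho^{5/2}$, so the remainder is at most $C\rho^{5d/2+1-K/2}$.

\subsection{Proof of Lemma \ref{lem:shell}}\label{pf:shell}
Let $I''$ be a compact interval that contains $I$ in its interior and lies in the interior of $I'$. The momenta selected by $Q_{I''}$ and by $1-Q_{I'}$ are at distance at least $c\rho$. Hence $(1-Q_{I'})\Vf Q_{I''}=0$ for large $\rho$. Since $\delta$ is arbitrary, $(1-Q_{I'})VQ_{I''}$ is negligible. The same holds for $(1-Q_{I''})VQ_I$.

Let $X=(1-Q_{I'})P_I$, so that $H_0X-XH=-(1-Q_{I'})VP_I$. Let $\mu$ be the midpoint of $\rho^2I$, and let $r$ be half its length. As in \cite{DavisKahan}, we have
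\[
 \|(H_0-\mu)X\|\ge(r+c\rho^2)\|X\|,\qquad\|X(H-\mu)\|\le r\|X\| .
\]
Therefore
\[
 \|X\|\le C\rho^{-2}\|(1-Q_{I'})VP_I\|\le C\rho^{-2}\|(1-Q_{I''})P_I\|+\text{negligible}.
\]
Iterating along any fixed number of nested intervals shows that $X$ is negligible.

For $Y=(1-P_{I'})Q_I$ we have $HY-YH_0=(1-P_{I'})VQ_I$. The same argument gives
\[
 \|Y\|\le C\rho^{-2}\|(1-P_{I'})Q_{I''}\|+\text{negligible},
\]
and we iterate again. The last assertion follows by inserting $P_{I''}$, which commutes with $e^{-itH}$.

\subsection{Proof of Lemma \ref{lem:chain}}\label{pf:chain}
Let $\Lambda=dR^d/\kappa$ and $B=\rho^{1/2}+2R$. Let $D_j$ be the largest diameter of a subchain whose hops span a space of dimension at most $j$. Then $D_0=0$.

Consider a subchain whose hops span a space $E$ of dimension $j\ge1$, and let $\xi$ be one of its points. Starting from $\xi$, we add adjacent hops one at a time until they span $E$. Before the last addition they span a smaller space, so the resulting piece has diameter at most $D_{j-1}+R$. Choose a basis $\theta_1,\dots,\theta_j$ of $E$ among its hops.

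If the hop $\theta_i$ starts at $\xi_i$, then resonance gives $|\theta_i\cdot\xi_i|\le(\rho^{1/2}+R^2)/2$. Hence $|\theta_i\cdot\xi|\le R(B+D_{j-1})$. The vectors of the dual basis of $E$ have length at most $R^{j-1}/\kappa$. So the orthogonal projection of $\xi$ onto $E$ has length at most $\Lambda(B+D_{j-1})$.

All points of the subchain have the same projection onto $E^\perp$. Thus $D_j\le2\Lambda(B+D_{j-1})$, which gives $B+D_j\le3\Lambda(B+D_{j-1})$. The lemma follows by induction on $j$.

\subsection{Proof of Lemma \ref{lem:gauge}}\label{pf:gauge}
For $0\le j\le M$ we construct unitaries $U_j$ such that
\[
 U_jHU_j^*=H_0+W_j+R_j+O(\rho^{1-M/3}).
\]
Here $W_j$ and $R_j$ are self-adjoint with frequencies in $\Theta_{(M+1)^j}$, the operator $W_j$ is resonant, and
\[
 \wn{W_j}\le C\rho^{1/10},\qquad\wn{R_j}\le C\rho^{1/10-2j/5}.
\]
We start from $U_0=1$, $W_0=0$ and $R_0=\Vf$.

Split $R_j=R'+R''$, where $R'$ keeps the resonant hops and $R''$ keeps the others. Both parts are self-adjoint, because a hop is resonant exactly when its reverse is. Define $A$ by dividing each symbol of $R''$ by $|\xi+\theta|^2-|\xi|^2$. Then $A^*=-A$, the operator $A$ preserves $H^2$, and \eqref{e:comm} gives
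\[
 [A,H_0]=-R'',\qquad\wn{A}\le C\rho^{-2(j+1)/5}.
\]
Consequently
\[
 e^A(H_0+W_j+R_j)e^{-A}=H_0+(W_j+R')+\sum_{l\ge1}\frac1{l!}\,\mathrm{ad}_A^l\Bigl(W_j+R_j-\frac{R''}{l+1}\Bigr).
\]
We set $U_{j+1}=e^AU_j$ and $W_{j+1}=W_j+R'$, and we let $R_{j+1}$ be the sum of the terms with $l\le M$. Then $\wn{R_{j+1}}\le C\rho^{1/10}\wn A$, and the remaining terms are $O(\rho^{1-M/3})$. This completes the induction.

Finally, we take $U=U_M$ and $W=W_M$, and absorb $R_M$ into the error. The statement about $U$ follows by truncating each of its $M$ exponential factors at order $M$ and enlarging $k$.

\subsection{Proof of Lemma \ref{lem:barrier}}\label{pf:barrier}
Let $k_0=2^M$. We apply Assumption \ref{as:sparse} with $\delta=1/(20k_0)$, and write $H^\flat=H_0+\Vf$. Constants may depend on $M$.

\smallskip
{\it Step 1: The barriers.} Since $\#\Theta_{k_0}\le\rho^{1/20}$, at most $2\rho^{1/20}$ directions are orthogonal to a nonzero element of $\Theta_{k_0}$. On each side of $\omega$, consider the directions whose angle with $\omega$ lies between $1/20$ and $1/10$. For large $\rho$, each of these two ranges contains an arc of length $3\rho^{-1/10}$ that is free of the orthogonal directions. Let $\Gamma_\pm$ be the open middle thirds of these arcs, and set
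\[
 \mathcal A=\{\rho/4<|\xi|<4\rho\},\qquad\mathcal S=\{\xi\in\mathcal A:\ \xi/|\xi|\in\Gamma_+\cup\Gamma_-\}.
\]
Since $|\theta|\le C\rho^{1/20}$, we have
\begin{equation}\label{e:divisor}
 \bigl|2\xi\cdot\theta+|\theta|^2\bigr|\ge c\rho^{9/10}|\theta|\qquad\text{for }\xi\in\mathcal S,\ \theta\in\Theta_{k_0}.
\end{equation}

Let $f(\xi)$ be a smooth function of the direction of $\xi$ that equals $1$ between the barriers on the side of $\omega$, and $0$ on the opposite side. We choose it to vary only in the middle thirds of $\Gamma_\pm$, with $|\partial^\alpha f|\le C_\alpha\rho^{-9|\alpha|/10}$ on $\mathcal A$.

\smallskip
{\it Step 2: Symbols.} Let $S^a$ be the class of $\rho$-dependent functions $b(x,\xi)=\sum_{\theta\in\Theta_k}b_\theta(\xi)e^{i\theta\cdot x}$, with $k$ bounded in terms of $M$, such that
\[
 \sum_\theta\sup_{\mathcal S}|\partial^\alpha b_\theta|\le C_\alpha\rho^{a-9|\alpha|/10}\qquad\text{for all }\alpha.
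\]
Orders add under multiplication. The derivative $\partial_\xi$ lowers the order by $9/10$, and $D=D_x$ raises it by at most $1/20$. We have $f\in S^0$, $\Vf\in S^{1/20}$ and $\xi\in S^1$.

For $b$ with frequencies in $\Theta_{k_0}$, define the vector field
\[
 \mathcal Kb=\sum_{\theta\ne0}\frac{\theta\,b_\theta(\xi)}{2\xi\cdot\theta+|\theta|^2}\,e^{i\theta\cdot x}.
\]
By \eqref{e:divisor}, $\mathcal K$ maps $S^a$ to $S^{a-9/10}$. This holds however small $|\theta|$ is, because the factor $|\theta|$ cancels. The field $\mathcal Kb$ is a gradient in $x$, and
\begin{equation}\label{e:K}
 2\xi\cdot\mathcal Kb-i\operatorname{div}_x\mathcal Kb=b-b_0 .
\end{equation}

\smallskip
{\it Step 3: Approximate Bloch waves.} We solve the Riccati equation for a phase gradient by iteration. Let $w_0=0$ and
\[
 w_{j+1}=-\mathcal K(\Vf+w_j\cdot w_j),\qquad0\le j\le M.
\]
The field $w_{j+1}$ has frequencies in $\Theta_{2^j}$, so the iteration is well defined. By induction, $w_j\in S^{-17/20}$. For $j\ge1$ we have
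\[
 w_{j+1}-w_j=-\mathcal K\bigl((w_j+w_{j-1})\cdot(w_j-w_{j-1})\bigr),
\]
and therefore $w_{j+1}-w_j\in S^{-j}$.

Write $w=w_{M+1}=\nabla_x\phi$. For $\eta\in\mathcal S$, let $\Psi_\eta(x)=\exp\bigl(i\eta\cdot x+i\phi(x,\eta)\bigr)$. By \eqref{e:K},
\begin{equation}\label{e:bloch}
 H^\flat\Psi_\eta=\bigl(E(\eta)+r(x,\eta)\bigr)\Psi_\eta,\qquad r=w\cdot w-w_M\cdot w_M\in S^{-M}.
\end{equation}
Here $E\in S^2$ is the sum of $|\eta|^2$ and the mean in $x$ of $\Vf+w_M\cdot w_M$. The complex phase $\phi$ may be arbitrarily large. We will use only pointwise identities in which $\Psi_\eta$ cancels, so no bound on $\phi$ is needed.

\smallskip
{\it Step 4: The symbol of $G$.} For any function $b(x)$ we have $(D-\eta)(b\Psi_\eta)=\bigl((D+w)b\bigr)\Psi_\eta$. The components of $D+w$ commute, because $w$ is a gradient. Set $B_\alpha=(D+w)^\alpha1$. Then $B_0=1$, and $B_\alpha\in S^{|\alpha|/20-9/10}$ for $\alpha\ne0$. If $p(x,\xi)$ is a polynomial in $\xi$, and $p(x,D)$ is the differential operator with coefficients on the left, then
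\begin{equation}\label{e:action}
 p(x,D)\Psi_\eta=\Bigl(\sum_\alpha\frac1{\alpha!}\,\partial_\xi^\alpha p(x,\eta)\,B_\alpha(x,\eta)\Bigr)\Psi_\eta .
\end{equation}
This suggests the definitions
\[
 \mathcal Lb=\sum_{1\le|\alpha|\le M}\frac1{\alpha!}\,B_\alpha\,\partial_\xi^\alpha b,\qquad g=\sum_{j=0}^M(-\mathcal L)^jf .
\]
The operator $\mathcal L$ maps $S^a$ to $S^{a-1}$. Hence $g\in S^0$ and
\begin{equation}\label{e:g}
 (1+\mathcal L)g=f+r',\qquad r'\in S^{-M}.
\end{equation}
Every term of $\mathcal L$ contains a derivative in $\xi$, so $g=f$ wherever $f$ is locally constant. We may therefore extend $g$ smoothly to $\mathcal A$ by setting $g=f$ outside $\mathcal S$. The symbol bounds then hold on all of $\mathcal A$.

\smallskip
{\it Step 5: The commutator.} For a symbol $b$, define
\[
 \mathcal Cb=(2\xi\cdot D+D\cdot D)b-\sum_{1\le|\beta|\le M}\frac1{\beta!}\,\partial_\xi^\beta b\;D^\beta\Vf .
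\]
If $b$ is a polynomial in $\xi$ of degree at most $M$, then $\mathcal Cb$ is exactly the symbol of $[H^\flat,b(x,D)]$. We claim that
\begin{equation}\label{e:claim}
 \mathcal Cg\in S^{2-M/2}.
\end{equation}

Fix $\eta\in\mathcal S$. Let $g^\eta(x,\xi)$ be the Taylor polynomial of $g$ in $\xi$ at $\eta$, of degree $M$, and let $P=g^\eta(x,D)$. We compute $\Psi_\eta^{-1}[H^\flat,P]\Psi_\eta$ in two ways.

First, \eqref{e:action} and \eqref{e:g} give $P\Psi_\eta=(f(\eta)+r')\Psi_\eta$. Together with \eqref{e:bloch}, this yields
\begin{align*}
 \Psi_\eta^{-1}[H^\flat,P]\Psi_\eta={}&fr+\bigl((D+\eta+w)^2+\Vf-E\bigr)r'\\
 &-\sum_{|\alpha|\le M}\frac1{\alpha!}\,\partial_\xi^\alpha g\,(D+w)^\alpha r,
\end{align*}
where all symbols are evaluated at $(x,\eta)$. As a function of $(x,\eta)$, the right side belongs to $S^{2-M}$.

Second, we apply \eqref{e:action} to $p=\mathcal Cg^\eta$, which has degree at most $M+1$. The $\xi$-derivatives of $g^\eta$ at $\eta$ agree with those of $g$ up to order $M$, and vanish beyond it. So the result differs from $(1+\mathcal L)\mathcal Cg$ at $(x,\eta)$ by a finite linear combination of terms of two kinds:
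\begin{align*}
 &B_\alpha\;\partial_\xi^{\alpha+\beta}g\;D^\beta\Vf&&\text{with }|\alpha|,|\beta|\le M\text{ and }|\alpha+\beta|>M,\\
 &B_\alpha\;D_j\partial_\xi^{\gamma}g&&\text{with }|\gamma|=M\text{ and }|\alpha|=M+1.
\end{align*}
By Step 2, each of these terms belongs to $S^{1-M/2}$.

Comparing the two computations gives $(1+\mathcal L)\mathcal Cg\in S^{2-M/2}$. We know a priori that $\mathcal Cg\in S^2$, and $\mathcal L$ lowers the order by one. Repeated use of the identity $\mathcal Cg=(1+\mathcal L)\mathcal Cg-\mathcal L\mathcal Cg$ now proves \eqref{e:claim}. On $\mathcal A\setminus\mathcal S$ the symbol $g$ is locally constant, so $\mathcal Cg=0$ there.

\smallskip
{\it Step 6: The operator.} Let $\chi$ be a continuous cut-off with $0\le\chi\le1$ that is supported in $\mathcal A$ and equals $1$ for $\rho/3\le|\xi|\le3\rho$. Define
\[
 G=\sum_\theta e^{i\theta\cdot x}(\chi g_\theta)(D).
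\]
Properties (1) and (2) hold by construction. The first two bounds in (3) follow from $g\in S^0$ and \eqref{e:comm}.

For $\rho/2\le|\xi|\le2\rho$, the symbol of $[H^\flat,G]$ is
\[
 (2\xi\cdot D+D\cdot D)g-\sum_{\theta\in\Theta}V_\theta e^{i\theta\cdot x}\bigl(g(x,\xi+\theta)-g(x,\xi)\bigr).
\]
By Taylor's formula, it differs from $\mathcal Cg$ by at most $C\rho^{1/20-17(M+1)/20}$ in the norm \eqref{e:class}. Moreover, $\|[V-\Vf,G]\|\le C\rho^{-M}$. The last bound in (3) now follows from \eqref{e:claim}.

\subsection{Proof of Theorem \ref{thm:confine}}\label{pf:confine}
Let $\|v\|=1$, with $\hat v$ supported in $\{|\xi-\rho\omega|\le\rho/100\}$, and let $v(t)=e^{-itH}v$. Take $M=6N+10$, where we may assume that $N$ is a positive integer.

Suppose first that $d=2$, and let $Q=\one(\,||D|-\rho|\le\rho/50)$. By Lemma \ref{lem:shell}, $(1-Q)v(t)$ is negligible for all $t$. Let $G$ be as in Lemma \ref{lem:barrier}, so that $\|[H,G]v(t)\|\le C\rho^{2-M/2}$. Since $Gv=v$, Duhamel's formula gives
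\[
 \|Gv(t)-v(t)\|=\|Gv(t)-e^{-itH}Gv\|\le C|t|\rho^{2-M/2}\le C\rho^{-N}.
\]
Thus $v(t)=GQv(t)+O(\rho^{-N})$. The Fourier transform of $GQv(t)$ is supported within $C\rho^{1/20}$ of the set where $||\xi|-\rho|\le\rho/50$ and the angle with $\omega$ is at most $1/10$. For large $\rho$ this support lies in $\{|\xi-\rho\omega|\le\rho/4\}$, as required.

Now suppose that Assumption \ref{as:angles} holds. We apply it with the number $k=k(M)$ of Lemma \ref{lem:gauge} and with $\delta=\min\{1/M,\,1/(4d(d+1))\}$. By Lemma \ref{lem:chain} with $R=k\rho^\delta$ and $\kappa=\rho^{-\delta}$, every chain with hops in $\Theta_k$ has diameter at most $C\rho^{3/4}$.

Let $\mathcal I$ be the island formed by the points of all such chains that start in $\{|\xi-\rho\omega|\le\rho/50\}$. It is a countable union of compact sets, and it lies in $\{|\xi-\rho\omega|\le\rho/10\}$. The resonant operator $W$ preserves the range of $\one_{\mathcal I}(D)$. Since $W$ is self-adjoint, $H_0+W$ commutes with $\one_{\mathcal I}(D)$. By Lemma \ref{lem:gauge} and Duhamel's formula,
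\[
 v(t)=U^*e^{-it(H_0+W)}Uv+O(\rho^{-N}).
\]
Up to $O(\rho^{-N})$, the operators $U$ and $U^*$ move Fourier supports by at most $k\rho^\delta$. So, up to this error, $Uv$ has momenta in $\mathcal I$, the evolution keeps them there, and $U^*$ leaves them in $\{|\xi-\rho\omega|\le\rho/4\}$.

\subsection{Proof of Lemma \ref{lem:return}}\label{pf:return}
We apply Lemma \ref{lem:smooth} to $f=\psi(\cdot/\rho^2)$. Each $f^{(k)}(H_0)\delta_y$ equals $\rho^{d-2k}$ times a fixed Schwartz function of $\rho(x-y)$. Since $K$ is arbitrary, $\|u_y\|\le C\rho^{d/2}$, and the $L^2$ norm of $u_y$ on $\{|x-y|>1/4\}$ is negligible.

By Lemma \ref{lem:shell}, $\hat u_y$ is negligible outside $\{||\xi|-\rho|\le\rho/200\}$. Choose finitely many smooth functions $\chi_j$ that sum to $1$ on $\{||\xi|-1|\le1/200\}$, each supported in a ball of radius $1/100$ centered at a unit vector $\omega_j$. Then $u_y=\sum_j\chi_j(D/\rho)u_y$ up to a negligible error. So it suffices to treat one piece $v=\chi_j(D/\rho)u_y$. The kernel of $\chi_j(D/\rho)$ is a rescaled Schwartz function, so $v$ is negligible in $L^2$ on $\{|x-y|>1/2\}$.

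Choose coordinates with $y=0$ and $\omega_j=(1,0,\dots,0)$, and let $v(t)=e^{-itH}v$. Fix a real $q\in C_c^\infty((-2,-1))$ with $\int q^2=1$, and let $\gamma(s)=\int_s^\infty q^2$. Define
\[
 m(t)=\langle\gamma(x_1-\rho t)v(t),v(t)\rangle,\qquad q_t=q(x_1-\rho t).
\]
Then $m(0)$ is negligible. The potential commutes with $\gamma(x_1-\rho t)$, so $i[H,\gamma(x_1-\rho t)]=-2q_tD_1q_t$. Hence
\begin{align*}
 m'(t)&=\langle(\rho-2D_1)q_tv(t),q_tv(t)\rangle\\
 &\le\|\one(D_1<\rho/2)\,q_tv(t)\|\;\|(\rho-2D_1)q_tv(t)\| .
\end{align*}
By conservation of energy, the second factor is at most $C\rho\|v\|$. For $0\le t\le\rho^N$, Theorem \ref{thm:confine} with arbitrarily large exponents shows that $\one(D_1<3\rho/4)v(t)$ is negligible. Moreover,
\[
 \|\one(D_1<\rho/2)\,q_t\,\one(D_1\ge3\rho/4)\|\le C\int_{|s|\ge\rho/4}|\hat q(s)|\,ds,
\]
which is negligible. So the first factor is negligible, and therefore $m(t)$ is negligible for $0\le t\le\rho^N$.

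It follows that $v(t)$ is negligible in $L^2$ on the half-space $\{x_1\le\rho t-2\}$. If $\rho t\ge T+3$, this half-space contains the ball of radius $1/4$ around any point at distance at most $T$ from $y$. This proves the lemma for $t>0$. Negative times follow by taking complex conjugates and exchanging $x$ and $y$.

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:dos}}\label{pf:main}
Fix $x,y$ with $|x-y|\le T$ and a large integer $N$. Define the compactly supported measure
\[
 d\nu_{xy}(\mu)=\psi(\mu/\rho^2)^2\,de(\mu;x,y).
\]
Its Fourier transform is $\hat\nu_{xy}(t)=\langle e^{-itH}u_y,u_x\rangle$. By Lemma \ref{lem:return}, $|\hat\nu_{xy}|\le C\rho^d$, and $\hat\nu_{xy}(t)$ is negligible for $(T+3)/\rho\le|t|\le\rho^N$. Let $F(\mu)=\nu_{xy}((-\infty,\mu])$. We compare $F$ with two smoothed versions of itself.

\smallskip
{\it Step 1: Smoothing at width $\epsilon=\rho^{-N}$.} Choose a Schwartz function $\phi\ge0$ with $\int\phi=1$, such that $\phi>0$ on $[-1,1]$ and $\hat\phi$ is supported in $[-1,1]$. Let $\phi_\epsilon=\epsilon^{-1}\phi(\cdot/\epsilon)$. Fourier inversion gives $\phi_\epsilon*\nu_{xx}\le C\rho^d$. Since $\nu_{xx}\ge0$, it follows that $\nu_{xx}(J)\le C\rho^d(|J|+\epsilon)$ for every interval $J$.

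By the Cauchy--Schwarz inequality, $|\nu_{xy}|\le(\nu_{xx}+\nu_{yy})/2$. Hence $|F(\mu-s)-F(\mu)|\le C\rho^d(|s|+\epsilon)$, and
\begin{equation}\label{e:fine}
 \|F-F*\phi_\epsilon\|_\infty\le C\rho^{d-N}.
\end{equation}

\smallskip
{\it Step 2: Smoothing at width $\sigma=\rho^{1/2}$.} Choose $\zeta\in C_c^\infty((-1,1))$ with $\int\zeta=1$ and $\int s^j\zeta(s)\,ds=0$ for $1\le j<2N$. Let $\zeta_\sigma=\sigma^{-1}\zeta(\cdot/\sigma)$. The function $(F-F*\zeta_\sigma)*\phi_\epsilon$ has Fourier transform
\[
 \frac{1-\hat\zeta(\sigma t)}{it}\,\hat\phi(\epsilon t)\,\hat\nu_{xy}(t),
\]
and the first factor is bounded by $C\sigma\min\{1,|\sigma t|^{2N-1}\}$. In the inversion integral, the range $|t|\le(T+3)/\rho$ contributes at most $C\rho^d(\sigma/\rho)^{2N}=C\rho^{d-N}$. The remaining range has $|t|\le\rho^N$, so its contribution is negligible. Together with \eqref{e:fine}, this gives
\[
 \|F-F*\zeta_\sigma\|_\infty\le C\rho^{d-N}.
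\]
Since $\psi=1$ near $1$, the difference $F(\mu)-e(\mu;x,y)$ is constant for $|\mu-\lambda|\le\sigma$. Therefore
\begin{equation}\label{e:coarse}
 \bigl|e(\lambda;x,y)-(e(\cdot\,;x,y)*\zeta_\sigma)(\lambda)\bigr|\le C\rho^{d-N}.
\end{equation}

\smallskip
{\it Step 3: The expansion.} The convolution in \eqref{e:coarse} is the kernel of $f(H)$, where $f(\mu)=\int_{-\infty}^{\lambda-\mu}\zeta_\sigma$. We cut $f$ off smoothly in $(-2\rho^2,-\rho^2)$, which for large $\rho$ lies below the spectra of $H$ and $H_0$. Then Lemma \ref{lem:smooth} applies, and we use it with $K'$ in place of $K$, where $K'\ge K$ and $3d+1-K'/2\le d-N$. By Sobolev embedding, its remainder is $O(\rho^{d-N})$ pointwise.

The kernel of $(-1)^kf^{(k)}(H_0)$ is $(\partial_\lambda^ke_0(\cdot\,;x-y)*\zeta_\sigma)(\lambda)$. By Taylor's formula, the moment conditions on $\zeta$, and \eqref{e:free}, it equals
\[
 \partial_\lambda^ke_0(\lambda;x-y)+O(\sigma^{2N}\rho^{d-2N}).
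\]
Hence
\[
 e(\lambda;x,y)=\sum_{k=0}^{K'}a_k(x,y)\,\partial_\lambda^ke_0(\lambda;x-y)+O(\rho^{d-N}).
\]
We take $N\ge K$ and bound the terms with $k\ge K$ by \eqref{e:free}. This proves the estimate in Theorem \ref{thm:main}. For $d=2$, the potential entered the proof only through its $C_b^\infty$ bounds and Assumption \ref{as:sparse}, which gives the stated uniformity.

\smallskip
For part (1) of Corollary \ref{cor:dos}, we apply the theorem with $2K$ terms and use $e_0(\lambda;0)=c_d\lambda^{d/2}$. The means exist because $a_k(x,x)$ is a polynomial in derivatives of the almost periodic function $V$. For $d=2$ we have $c_2=1/4\pi$, and the terms with $k\ge2$ vanish.

For part (2), $e(\cdot\,;x,x)$ is constant on a gap, whereas the finite sum in part (1) increases at a rate of at least $c\lambda^{d/2-1}$. For part (3), $|u(x)|^2$ is at most the jump of $e(\cdot\,;x,x)$ at $\lambda$, whereas the finite sum is continuous. Both claims follow because the number of terms in part (1) is arbitrary.

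\subsection{Proof of Proposition \ref{prop:examples}}\label{pf:examples}
Let $\Vf$ retain the Fourier modes $n\in\Z^m$ of $\mathcal V$ with $|n|\le\rho^{\delta'}$, where $0<\delta'\le\delta/2m$. Its frequencies are $\theta_n=\Omega^Tn$. There are at most $C\rho^{\delta/2}$ of them, their lengths are at most $C\rho^{\delta/2}$, and the omitted tail is negligible because $\mathcal V$ is smooth. This proves (1).

If $\mathcal V$ is a trigonometric polynomial, we take $\Vf=V$. Then $\Theta_k$ is a finite set independent of $\rho$, so Assumption \ref{as:angles} holds.

In the other two cases it suffices to find $c,\tau>0$ such that
\begin{equation}\label{e:dioph}
 |\theta_{n_1}\wedge\dots\wedge\theta_{n_j}|\ge c\,\bigl(\max_i|n_i|\bigr)^{-\tau}
\end{equation}
whenever the left side is nonzero. Indeed, we may then take $\delta'=\delta/(2m+2\tau)$. Each coordinate of the wedge product is a polynomial of degree at most $d$ in the entries of $\Omega$, with integer coefficients of size at most $C\max_i|n_i|^d$.

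If the entries of $\Omega$ are algebraic, then a fixed integer multiple of each nonzero coordinate is a nonzero algebraic integer in a fixed number field. Its conjugates are at most $C\max_i|n_i|^d$, and their product has modulus at least one. This gives \eqref{e:dioph}.

Finally, on a fixed cube, a nonzero integer polynomial of degree at most $d$ has modulus less than $s$ on a set of measure at most $Cs^{1/d}$ \cite{BG}. So the Borel--Cantelli lemma gives \eqref{e:dioph} for almost every $\Omega$ as soon as $\tau>d^2m$.

\end{document}
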